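\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ovl}{\overline}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{claim}{Claim}

\begin{document}
\title[Quasisymmetric embeddings of surfaces]{Quasisymmetric embeddings of compact surfaces in three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30L05; Secondary 30L10, 30C65, 35J92}

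\maketitle

\begin{abstract}
  A compact orientable metric surface that is Ahlfors 2-regular and
  linearly locally contractible is known to be quasisymmetrically
  equivalent to a smooth surface. We show that if the dimension 2 is
  replaced by any number less than 3, the surface still embeds
  quasisymmetrically in $\R^3$, quantitatively. Consequently, a
  linearly locally contractible compact surface embeds
  quasisymmetrically in $\R^3$ if and only if it is orientable and
  has conformal dimension less than 3.
\end{abstract}

\section{Introduction and statement of results}
Garsia \cite{Garsia} proved that every compact Riemann surface is
conformally equivalent to a smooth surface in $\R^3$. The conformal
geometry of a Riemannian metric on a compact orientable surface can
therefore always be realized in ordinary space.

This paper asks when the same can be done for a metric that is not
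smooth, and whose dimension may exceed two. Conformal mappings must
then give way to quasisymmetric ones. An embedding $f$ of one metric
space in another is \emph{quasisymmetric}, with \emph{distortion
  function} $\eta$, if $\eta$ is a homeomorphism of $[0,\infty)$ and
\begin{equation*}
  \frac{d(f(x),f(y))}{d(f(x),f(z))}\le\eta\left(\frac{d(x,y)}{d(x,z)}\right)
\end{equation*}
for all distinct points $x,y,z$. We refer to \cite{Heinonen} for the
basic theory.

A bounded metric space $X$ is \emph{linearly locally contractible} if,
for some $\Lambda\ge1$, every ball $B(x,r)$ with $r<(\diam X)/\Lambda$
can be contracted within $B(x,\Lambda r)$. It is \emph{Ahlfors
  $Q$-regular} if every ball of radius $r\le\diam X$ has
$Q$-dimensional Hausdorff measure comparable to $r^Q$. Quasisymmetric
mappings preserve the first property but not the second. The (Ahlfors
regular) \emph{conformal dimension} of $X$ is the infimum of all $Q$
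such that $X$ is quasisymmetrically equivalent to an Ahlfors
$Q$-regular space; see \cite{MackayTyson}.

Our starting point is the following uniformization theorem, proved by
Bonk and Kleiner \cite{BonkKleiner} for the sphere and by Geyer and
Wildrick \cite{GeyerWildrick} in general.

\begin{theorem}[Bonk--Kleiner, Geyer--Wildrick]\label{thm:GW}
  A metric compact orientable surface that is Ahlfors $2$-regular and
  linearly locally contractible is quasisymmetrically equivalent to a
  Riemannian surface of constant curvature, quantitatively.
\end{theorem}

Uniformization in weaker senses has since been extended to surfaces of
finite area \cite{Rajala,NtalampekosRomney}, and a proof of Cannon's
Conjecture, which motivated Theorem~\ref{thm:GW}, has been announced
\cite{OpenAI}. These results provide smooth models. However, many
natural surfaces have conformal dimension greater than $2$, and so
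have no smooth quasisymmetric model at all. The simplest is
\emph{Rickman's rug}, the plane with the metric
\begin{equation*}
  |u-u'|+|v-v'|^{1/(Q-1)},\qquad Q>2.
\end{equation*}
Its quotient torus has conformal dimension $Q$. Others come from
dynamics. The visual sphere of an expanding Thurston map without
periodic critical points is Ahlfors regular and linearly locally
contractible \cite{BonkMeyer}, and Thurston obstructions bound its
conformal dimension from below \cite{HaissinskyPilgrim}. Assouad's
theorem \cite{Assouad} embeds such surfaces quasisymmetrically in a
Euclidean space of large dimension. We show that three dimensions are
enough whenever there is room.

\begin{theorem}\label{thm:main}
  Let $(X,d)$ be a metric compact orientable surface. Assume that $X$
  is linearly locally contractible and Ahlfors $Q$-regular for some
  $Q<3$. Then there is a quasisymmetric embedding $f\colon X\to\R^3$
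  whose distortion function depends only on the data of $X$.
\end{theorem}

The \emph{data} are $Q$, $\Lambda$, and the constant of Ahlfors
regularity. The bound on $Q$ cannot be relaxed, and the theorem gives
a complete characterization.

\begin{corollary}\label{cor:main}
  A linearly locally contractible metric compact surface admits a
  quasisymmetric embedding in $\R^3$ if and only if it is orientable
  and its conformal dimension is less than $3$.
\end{corollary}

For example, consider a Thurston map as above with hyperbolic
orbifold. A recent preprint \cite{BianShen} proves the conjecture of
Bonk, Geyer, and Pilgrim that computes the conformal dimension of the
visual sphere from its obstructions. With this formula,
Corollary~\ref{cor:main} becomes an analogue of Thurston's criterion.
The visual sphere embeds quasisymmetrically in $\R^3$ exactly when the
canonical obstruction is empty or its transition matrix, formed with
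the weights $\deg^{-2}$ in place of $\deg^{-1}$, has spectral radius
less than $1$.

Fractal surfaces in $\R^3$ with quasisymmetric parametrizations were
constructed by Bishop \cite{Bishop}, by David and Toro
\cite{DavidToro}, and by Meyer \cite{Meyer}. These are images of the
standard plane or sphere, and so have conformal dimension $2$. A rug
with $Q<3$ embeds as the product of a line and a snowflake curve. We
know of no earlier general result of this kind for surfaces of
conformal dimension greater than $2$. The closest analogue is one
dimension lower: Ha\"issinsky \cite{Haissinsky} embeds a class of
carpets of conformal dimension less than $2$ in the sphere, by filling
their holes and applying the theorem of Bonk and Kleiner. No such
uniformization theorem is available in dimension three. We also note
that Theorem~\ref{thm:main} has no bi-Lipschitz version, even when
$Q=2$ \cite{Laakso}.

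The embedding is obtained as a limit. We first give $X$ a nested
sequence of polyhedral approximations. Suppose that one approximation
has been embedded as a smooth surface, with some distortion at the
scale of its tiles. We need to embed a finer one nearby, with a
distortion that does not depend on the previous distortion. To do so,
we cut the surface into small faces. In each face we spread a thin
boundary collar and a single interior tile over the whole available
area. What remains of the face is an annulus, which carries nearly all
of its geometry, and we fold this annulus into a very thin tube. This
is the main step. For a suitable $p<3$, a $p$-harmonic function and
its conjugate map the annulus onto a rug of dimension $p$, and a
Koebe-type estimate shows that every tile becomes round in the metric
of the rug. The rug in turn fits into the tube. The use of an energy
minimizer and its conjugate as coordinates is classical for $p=2$, and
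is central to \cite{Rajala}. The successive folding is in the spirit
of the Nash--Kuiper construction.

\section{Background and preliminary results}
\subsection{Notation}
Surfaces are connected and, unless stated otherwise, have no boundary.
Open and closed balls are denoted by $B(x,r)$ and $\ovl B(x,r)$. A map
is a \emph{local quasisimilarity} with constant $L$ if, on each ball
of radius $1/L$, it becomes $L$-bi-Lipschitz after the target metric
is multiplied by a suitable factor.

Let $\Sigma\subset\R^3$ be a smooth surface and $z\in\Sigma$. We call
the ball $B(z,\rho)$ \emph{flat} if $\Sigma\cap B(z,\rho)$ lies in the
graph of a function $\varphi$, defined on the disk of radius $\rho$ in
the tangent plane at $z$, with $|D^2\varphi|\le1/(10\rho)$. Smaller
concentric balls are then flat as well.

\subsection{Quasiconformality and quasisymmetry}
We use the following form of Koebe's theorem
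\cite[Theorem~2.4]{Vaisala}.

\begin{proposition}\label{prop:koebe}
  A $K$-quasiconformal embedding $G$ of the unit disk in the plane is
  quasisymmetric on $B(0,1/2)$, with distortion depending only on $K$.
  In particular, for $t\le1/2$, the set $G(B(0,t))$ contains a disk
  about $G(0)$ whose radius is comparable to $\diam G(B(0,t))$.
\end{proposition}

The next lemma is the source of the restriction $Q<3$. It is closely
related to the embeddings of Grushin planes in \cite{RomneyVellis}.

\begin{lemma}\label{lem:snowflake}
  Let $1<q<2$. There is an embedding $\Phi$ of the closed upper
  half-plane in $\R^2$, smooth in the interior, such that the maps
  \begin{equation*}
    \zeta\mapsto h^{-1/q}\bigl(\Phi(w+h\zeta)-\Phi(w)\bigr),
    \qquad h=\operatorname{Im}w>0,
  \end{equation*}
  are diffeomorphisms of $\ovl B(0,1/2)$ onto their images, and are
  bounded in $C^2$ together with their inverses, uniformly in $w$.
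\end{lemma}

\begin{proof}
  A von Koch curve with a suitable angle gives a map
  $\gamma\colon\R\to\R^2$ for which $|\gamma(s)-\gamma(t)|$ is
  comparable to $|s-t|^{1/q}$; see \cite{Assouad}. Its image is a
  quasicircle through $\infty$. Let $\psi$ be a conformal map of the
  upper half-plane onto the domain to its left, fixing $\infty$. Then
  $\psi^{-1}\circ\gamma$ is a quasisymmetric homeomorphism of $\R$. Let
  $B$ be its Douady--Earle extension \cite{DouadyEarle}, and put
  $\Phi=\psi\circ B$. The map $\Phi$ is quasisymmetric and agrees with
  $\gamma$ on $\R$, so the diameter of $\Phi(B(w,h/2))$ is comparable
  to $h^{1/q}$. The derivative bounds follow for $B$ from the
  naturality and continuity of the extension, and for $\psi$ from
  Koebe's theorem.
\end{proof}

\subsection{$p$-harmonic functions}
On an oriented surface with a smooth Riemannian metric, a function $u$
is \emph{$p$-harmonic} if it locally minimizes $\int|\nabla u|^p\,dA$.
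Locally it has a \emph{conjugate} $v$, defined by
$dv=|\nabla u|^{p-2}\,{*du}$. The two gradients are orthogonal, and
\begin{equation}\label{eq:conj}
  |\nabla v|=|\nabla u|^{p-1},\qquad du\wedge dv=|\nabla u|^p\,dA.
\end{equation}

\begin{proposition}\label{prop:pharm}
  A $p$-harmonic function is of class $C^{1,\alpha}$, with interior
  estimates in terms of its oscillation \cite{Tolksdorf}. If it is not
  constant, the zeros of its gradient are isolated and have negative
  index \cite{Manfredi,AlessandriniSigalotti}.
\end{proposition}

Where $|\nabla u|$ lies between two positive constants, the equation
is uniformly elliptic and Schauder theory bounds all derivatives.

\subsection{The data of $X$ and standing assumptions}
\textbf{Until the end of the proof of Theorem~\ref{thm:main}, the
  surface $X$ satisfies the hypotheses of that theorem and has
  diameter $1$. We put $p=(Q+3)/2$ and $q=p-1$. A constant is called
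  \emph{uniform} if it depends only on the data, and the symbols
  $\lesssim$ and $\approx$ refer to uniform constants.}

Since $Q\ge2$, we have $2\le Q<p<3$. Ahlfors regularity is used only
through the following consequence: for $r\le R$,
\begin{equation}\label{eq:count}
  \text{an $r$-separated subset of a ball of radius $R$ has
    $\lesssim(R/r)^Q$ points.}
\end{equation}
Linear local contractibility provides a uniform $L\ge1$ such that the
following hold for $r\le1/L$.
\begin{enumerate}
\item[(a)] Any two points $x,y$ are joined by an arc of diameter at
  most $Ld(x,y)$.
\item[(b)] Each ball $B(x,r)$ lies in the interior of a closed Jordan
  disk contained in $B(x,Lr)$.
\item[(c)] Two loops at uniform distance at most $r$ are joined by a
  homotopy whose tracks have diameter at most $Lr$.
\end{enumerate}
For (b), enclose $\ovl B(x,r)$ in a compact connected subsurface of
diameter $\lesssim r$. Each of its boundary curves is null-homotopic
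in a ball of radius $\lesssim r$, and so bounds a disk there. One of
these disks must contain the subsurface, since otherwise $X$ itself
would be small.

Finally, we need Mackay's theorem \cite{Mackay} on straightening
arcs, which applies by (a) and \eqref{eq:count}.

\begin{theorem}[Mackay]\label{thm:mackay}
  There is a uniform $L'$ with the following property. Given an arc in
  $X$ and $\eps>0$, there is an arc $\alpha$ in its
  $\eps$-neighborhood, with the same endpoints, such that any
  $x,y\in\alpha$ with $d(x,y)\le\eps/L'$ bound a subarc of diameter at
  most $L'd(x,y)$.
\end{theorem}

We then say that $\alpha$ is \emph{straight below the scale}
$\eps/L'$.

\section{Finding a polyhedral structure}
A \emph{cellulation} of a surface is a decomposition into closed
disks, called \emph{tiles}, by a finite graph whose vertices have
degree $2$ or $3$. Each tile is required to have at least three edges.
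The \emph{cells} are the vertices, the closed edges, and the tiles.
Because of the bound on the degree, every union of tiles is a
$2$-manifold with boundary.

Bonk and Kleiner \cite{BonkKleiner} approximate a metric sphere by a
triangulation at each scale. We need approximations that are nested,
and whose disjoint cells are far apart. They will be built from fine
to coarse.

\begin{lemma}\label{lem:coarsen}
  There are uniform constants $C_0>1>\delta_0>0$ with the following
  property. Let $r\le1/C_0$, and let $\cC'$ be a cellulation of $X$
  whose tiles have diameter at most $\delta_0r$. Then $\cC'$
  subdivides a cellulation whose tiles have diameter at most $C_0r$
  and whose disjoint cells are at distance at least $\delta_0r$.
\end{lemma}

\begin{proof}
  We measure distances in units of $r$.

  \emph{Step 1: a system of disjoint arcs.} Fix a maximal
  $1$-separated set $A$, and call $a,b\in A$ neighbors if
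  $d(a,b)\le3$. Use Theorem~\ref{thm:mackay} to choose arcs
  $\alpha_a\subset B(a,1/4)$, starting at $a$ and of diameter at least
  $1/(10L)$, that are straight below a uniform scale. We add further
  arcs in several rounds. Each endpoint $z$ of an added arc will be
  \emph{attached} to an earlier arc, lying at a distance $t_z>0$ from
  $z$. With a large parameter $H$, we maintain two conditions.
  \begin{enumerate}
  \item[(i)] The arcs are disjoint, and each arc $\alpha$ is straight
    below some scale $\eps_\alpha$.
  \item[(ii)] The balls $B_z=\ovl B(z,Ht_z)$ are disjoint. Each meets
    only the two arcs $\alpha,\beta$ associated with $z$, and has
    radius at most $\min\{\eps_\alpha,\eps_\beta,1/(100L)\}$.
  \end{enumerate}

  Let $a,b$ be neighbors. Divide the arcs meeting $B(a,7L)$ into
  classes, two being in the same class if they are linked by a chain
  of attachments among these arcs. Suppose that $\alpha_a$ and
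  $\alpha_b$ are in different classes. Neither is covered by the balls
  $B_z$, so they are joined by an arc in $B(a,5L)$ with endpoints
  outside these balls. Make detours along the Jordan curves given by
  (b), and then apply Theorem~\ref{thm:mackay}. This gives a
  straightened arc in $B(a,6L)$ that avoids every $B(z,Ht_z/(2L))$.

  Choose $t$ so that $Ht$ is much smaller than the scale of this arc,
  the distances between the existing arcs, and all existing numbers
  $\eps_\alpha$ and $t_z$. Let $\beta$ be the subarc that begins at
  the last point at distance $t$ from the class of $\alpha_a$, and
  ends at the next point at distance $t$ from an arc outside that
  class. Add $\beta$, attaching its ends to the nearest arcs. Then (i)
  and (ii) hold with $H/(4L)$ in place of $H$, and two classes have
  merged.

  By \eqref{eq:count}, the pairs of neighbors can be colored with a
  uniform number of colors so that pairs of the same color are $100L$
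  apart. We treat one color at a time, and all pairs of that color
  simultaneously. The number of rounds needed for a pair is at most
  the number of arcs meeting $B(a,7L)$. By induction over the colors,
  the total number of rounds is bounded by a uniform constant that
  does not depend on $H$. We may therefore prescribe the final value
  of $H$. At the end, all numbers $t_z$ and $\eps_\alpha$, and all
  distances between arcs, are at least some $\delta_1>0$ depending
  only on this value and the data.

  \emph{Step 2: a subgraph of $\cC'$.} Suppose that the tiles of
  $\cC'$ have diameter at most $s$, where $s$ is a small uniform
  multiple of $\delta_1$. Follow each arc $\alpha$ along the
  boundaries of the tiles it meets, and erase loops. Since $\alpha$ is
  straight, the resulting simple edge path $\alpha'$ is at Hausdorff
  distance $\lesssim s$ from $\alpha$. Moreover, points
  $x,y\in\alpha'$ with $d(x,y)\le\eps_\alpha/2$ bound a subpath of
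  diameter $\lesssim d(x,y)+s$.

  If the end $z$ of $\beta$ is attached to $\alpha$, join $\beta'$ to
  $\alpha'$ by an edge path in $B(z,C_1t_z)$ that meets them only at
  its endpoints, and discard the end of $\beta'$ beyond it. Call the
  resulting graph $G$. Each $z$ contributes at most one branch point,
  and any two points of $G\cap B(z,2C_1t_z)$ are joined in
  $G\cap B(z,C_2t_z)$. Here $C_1$ and $C_2$ are uniform and do not
  depend on $H$. We fix the final value of $H$ as a large uniform
  multiple of $C_2$. Then:
  \begin{enumerate}
  \item[$(*)$] Two points of $G$ at distance at most $s$ are joined by
    an arc in $G$ that either lies in one of the balls $B(z,C_2t_z)$
    or has diameter $\lesssim s$.
  \end{enumerate}

  \emph{Step 3: the tiles.} The graph $G$ passes near every point of
  $A$, and connects neighbors by paths of diameter $\lesssim1$. Given
  $x\in X$, surround a large ball about $x$ by a Jordan curve as in
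  (b), and follow this curve by a loop in $G$. By (c), the loop winds
  once around $x$. Hence the components of $X\setminus G$ have
  diameter $\lesssim1$. Take their closures and fill in the holes.
  This gives closed disks of diameter $\lesssim1$, any two of which
  are nested or have disjoint interiors. The maximal ones will be our
  tiles. Their boundaries form a graph $G_0\subseteq G$ with no
  leaves. No component of $G_0$ is a circle, since $X$ is not the
  union of two small disks.

  Each maximal unbranched path of $G_0$ begins at a branch point near
  some $z$. It leaves $B(z,Ht_z/2)$, because the part of $G$ in that
  ball lies in a tree with one branch point. On each such path, mark
  two vertices of $\cC'$ whose distances from $z$ are approximately
  $3C_2t_z$ and $4C_2t_z$. The marked points and the branch points of
  $G_0$ will be our vertices. If an arc as in $(*)$ has its endpoints
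  in $G_0$, then it lies in $G_0$ and contains at most one vertex.
  Thus disjoint cells in $G_0$ are at distance at least $s$. By (a),
  any two disjoint cells are at distance at least $s/L$. We take
  $\delta_0=s/L$.
\end{proof}

In a nested sequence of cellulations, we use the terms \emph{parent},
\emph{child}, and \emph{descendant of depth $k$} in the obvious way.

\begin{proposition}\label{prop:model}
  There are nested cellulations $\cC_0,\cC_1,\ldots$ of $X$, and for
  each tile a homeomorphism (its \emph{chart}) from a regular polygon
  with unit sides, taking sides to edges, such that the following
  statements hold. All constants, and the finite list in (3), depend
  only on the data.
  \begin{enumerate}
  \item For some $\lambda<1$, tiles of level $n$ have diameter
    $\approx\lambda^n$, and disjoint cells of level $n$ are at
    distance $\gtrsim\lambda^n$. No tile of level $n+1$ meets two
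    disjoint cells of level $n$.
  \item The charts of two tiles of the same level induce the same
    parametrization of a common edge.
  \item Each tile has at most $N$ children. Read in the charts, the
    inclusion of a child in its parent is a $\kappa$-Lipschitz
    piecewise linear map from a finite list, and it is affine on each
    side that is mapped into the boundary. Here $\kappa\le1/2$ and
    \begin{equation}\label{eq:subcritical}
      N\kappa^p<1.
    \end{equation}
  \item Adjacent edges of the same level in the boundary of a tile
    $\tau$ have comparable lengths in the chart of $\tau$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Put $\lambda_0=\delta_0/C_0$. Given $n$, start with the dual of a
  very fine triangulation, and apply Lemma~\ref{lem:coarsen} with
  $r=\lambda_0^k/C_0$ for $k=n,\ldots,0$. At level $k$, the tiles have
  diameter at most $\lambda_0^k$ and disjoint cells are
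  $\lambda_0^{k+1}$-separated. By \eqref{eq:count}, the first $k$
  levels have only finitely many possible combinatorial types. Let
  $n\to\infty$ along a subsequence on which these types stabilize and
  every cell converges in the Hausdorff metric.

  We obtain an infinite sequence of subdivisions of an abstract
  surface $S$, and a compact subset of $X$ for each cell. These sets
  satisfy the same two estimates. They cover $X$, and each is the
  union of the sets of its children. We measure distances between
  vertices in $X$. Two vertices $x,y$ in the boundary of a tile are
  joined along that boundary by a path of diameter $\lesssim d(x,y)$.
  To see this, consider the last level at which they lie on
  intersecting boundary edges.

  Keep only every $m$th level, and put $\lambda=\lambda_0^m$. Until
  $m$ is chosen, implied constants do not depend on it. By
  \eqref{eq:count}, tiles have boundedly many sides, and we may take
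  $N\lesssim\lambda^{-Q}$.

  Suppose that an edge is divided at the next level by vertices
  $x_0,\ldots,x_k$. Place $x_i$ in the unit interval at
  \begin{equation*}
    t_i=\frac{\diam\{x_0,\ldots,x_i\}}{\diam\{x_0,\ldots,x_k\}}.
  \end{equation*}
  Then move each $t_i$ by $\lesssim\lambda$, so that these numbers
  become strictly increasing multiples of a fixed small $\mu$, with
  $1/\mu$ an integer, $t_1=\mu$, and $t_{k-1}=1-\mu$. At any given
  vertex, all edges now shrink by the same factor $\mu$ from one level
  to the next. This will give (4).

  Let $\tau$ be a tile, and let $T$ be the barycentric subdivision of
  its decomposition into children. The numbers $t_i$, extended
  affinely, place the boundary vertices of $T$ on the boundary of a
  regular polygon. By the estimate on boundary paths, this placement
  is $C\lambda$-Lipschitz for the graph metric of $T$. It therefore
  extends to a placement $z$ of all vertices in the plane for which
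  all edges have length $\lesssim\lambda$. Among all extensions, now
  minimize
  \begin{equation*}
    \sum_{\text{edges }xy}\bigl(\lambda^2+|z(x)-z(y)|^2\bigr)^s.
  \end{equation*}
  For large $s$, the edges of the minimizer still have length
  $\lesssim\lambda$. Each interior vertex is a convex combination of
  its neighbors with positive weights, and no interior edge of $T$ has
  both ends on the boundary. By Floater's version of Tutte's theorem
  \cite[Theorem~4.1]{Floater}, such a placement, with the boundary
  mapped homeomorphically onto that of a convex polygon, extends to a
  piecewise linear homeomorphism.

  We choose one such drawing for each of the finitely many pairs of a
  combinatorial type and a boundary placement. This gives (2) and (3)
  with $\kappa\lesssim\lambda$. Since $p>Q$, condition
  \eqref{eq:subcritical} holds for large $m$, as do the bound
  $\kappa\le1/2$ and the last statement of (1).

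  Iterating the drawings realizes all the subdivisions in $S$, with
  mesh tending to zero. Send $x\in S$ to the common point of the
  subsets of $X$ assigned to the cells containing $x$. This map is
  continuous and onto, and it is injective by the separation estimate.
  We use it to identify $S$ with $X$.
\end{proof}

\subsection{Meshes}
A \emph{mesh} is a finite collection $\cP$ of tiles, possibly of
different levels, that cover $X$, have disjoint interiors, and are
such that the levels of intersecting tiles differ by at most one. The
charts define a piecewise Euclidean Riemannian metric $g_\cP$, and
hence a conformal structure. Balls of a uniform radius in $g_\cP$ are
uniformly bi-Lipschitz to planar disks, and disjoint tiles of $\cP$
are at $g_\cP$-distance $\gtrsim1$. By
Proposition~\ref{prop:model}(1), disjoint tiles $\tau,\tau'\in\cP$
also satisfy $\dist_d(\tau,\tau')\gtrsim\diam_d\tau$. We write
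$\cP^{(k)}$ for the mesh of all descendants of depth $k$.

The conformal structure of $\cP^{(k)}$ may degenerate as
$k\to\infty$. This does not happen if we refine only toward the edges.
For a tile $\tau$, let $\cW_n(\tau)$ consist of the descendants of
depth at most $n$ that miss $\partial\tau$ although their parents meet
it, together with the descendants of depth $n$ that meet
$\partial\tau$. By Proposition~\ref{prop:model}(1), the levels of
intersecting members differ by at most one.

\begin{lemma}\label{lem:whitney}
  For every tile $\tau$ and every $n$, there is a uniformly
  quasiconformal homeomorphism from $\tau$ with the metric of
  $\cW_n(\tau)$ to $\tau$ with the metric of its chart, which is the
  identity on $\partial\tau$.
\end{lemma}

\begin{proof}
  Lengths in $\partial\tau$ are measured in the chart of $\tau$. For
  each $\omega\in\cW_n(\tau)$, choose an edge
  $e(\omega)\subset\partial\tau$ that meets the parent of $\omega$ and
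  has the same level as that parent. Each edge is chosen boundedly
  often. If $\omega$ and $\omega'$ intersect, then by
  Proposition~\ref{prop:model}(1) a bounded chain of boundary edges
  joins $e(\omega)$ to $e(\omega')$. By (4), all edges in this chain
  have comparable lengths.

  Let $I\subset\partial\tau$ be an arc of length $a\le1/10$, and let
  $tI$ denote the concentric arc of length $ta$. We construct a
  function on $\tau$ that equals $1$ on $I$, vanishes on
  $\partial\tau\setminus3I$, and has Dirichlet energy $\lesssim1$ in
  the metric of $\cW_n(\tau)$.

  Let $\eps$ be a small uniform constant. Suppose first that some edge
  of depth $n$ meeting $3I$ has length at least $\eps a$. By going up
  a bounded number of levels and using (4), we see that $3I$ meets
  boundedly many edges of depth $n$. A cut-off function of the
  distance to $I$ then suffices.

  Otherwise, let $\psi$ be the piecewise linear function on
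  $\partial\tau$ that equals $1$ on $\frac32I$ and vanishes outside
  $2I$. Assign to $\omega$ the mean of $\psi$ over $e(\omega)$, and
  combine these values by a uniformly Lipschitz partition of unity.
  The result has the required boundary values, and its energy is
  \begin{equation*}
    \lesssim\sum_e\min\left\{\frac{|e|}{a},\frac{a}{|e|}\right\}^2,
  \end{equation*}
  where $e$ ranges over boundary edges of all levels within distance
  $\lesssim|e|$ of $2I$. Since each edge is at most half as long as
  its parent, the sum is $\lesssim1$.

  Now map $\tau$, with the metric of $\cW_n(\tau)$, conformally onto
  the unit disk by a map $\phi$ that sends three corners to the cube
  roots of unity. The curves joining $\phi(I)$ to
  $\phi(\partial\tau\setminus3I)$ have modulus $\lesssim1$, and the
  latter arc contains two of these roots. Hence
  $\diam\phi(I)\lesssim\diam\phi(I')$ whenever $I'$ is adjacent to $I$
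  and has the same length. Thus $\phi|_{\partial\tau}$ is uniformly
  quasisymmetric. Compose $\phi$ with a Beurling--Ahlfors extension
  \cite{Ahlfors} of $(\phi|_{\partial\tau})^{-1}$.
\end{proof}

\section{Folding an annulus into a tube}
By \eqref{eq:conj}, a $p$-harmonic function and its conjugate map a
unit disk on which $|\nabla u|\approx\rho$ to a set of width $\rho$
and height $\rho^q$. Such a set is round in the rug of dimension $p$.
The following distortion theorem shows that injectivity alone forces
$|\nabla u|$ to be roughly constant.

\begin{lemma}\label{lem:harnack}
  Let the disk $B(0,5)\subset\R^2$ carry a Riemannian metric from a
  family that is compact in $C^\infty$. Let $u$ be $p$-harmonic and
  without critical points, with conjugate $v$, and suppose that
  $(u,v)$ is injective. Then
  \begin{equation*}
    \sup_{B(0,1)}|\nabla u|\le C|\nabla u(0)|,
  \end{equation*}
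  where $C$ depends only on $p$ and the family.
\end{lemma}

\begin{proof}
  In this proof, implied constants depend on $p$ and the family.
  Assume that $u(0)=v(0)=0$, and put $\rho=|\nabla u|$ and
  $s=\max\{|u|,|v|^{1/q}\}$. Let $s_j$ be the maximum of $s$ on
  $\ovl B(0,j)$. We first bound $T=\log(s_2/s_1)$, which we may assume
  to be at least $1$.

  Let $\psi$ be the truncation of $T^{-1}\log(s/s_1)$ to $[0,1]$. It
  vanishes on $B(0,1)$. It equals $1$ on a path from $\ovl B(0,2)$ to
  $\partial B(0,4)$, obtained by lifting under $(u,v)$ a ray along
  which $s$ increases from $s_2$. Integrating along segments from
  $B(0,1)$ to this path gives $\int_{B(0,4)}|\nabla\psi|\gtrsim1$.

  On the other hand, $\nabla\psi$ vanishes almost everywhere outside
  $U=\{s_1<s<s_2\}$, and on $U$
  \begin{equation*}
    |\nabla\psi|\le T^{-1}\bigl(\rho/s+(\rho/s)^q\bigr).
  \end{equation*}
  In the $(u,v)$-plane, the set $\{s<t\}$ has area $4t^p$. Injectivity
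  and \eqref{eq:conj} therefore give
  \begin{equation*}
    \int_U(\rho/s)^p\,dA\le\iint_{s_1<s<s_2}s^{-p}\,du\,dv=4pT.
  \end{equation*}
  By H\"older's inequality,
  $1\lesssim T^{-1}(T^{1/p}+T^{q/p})\lesssim T^{-1/p}$. Hence
  $s_2\lesssim s_1$.

  The interior gradient estimate and \eqref{eq:conj} show that
  $s_1\lesssim\osc_{B(0,3/2)}u$. Consequently,
  \begin{equation}\label{eq:doubling}
    \osc_{B(0,2)}u\lesssim\osc_{B(0,3/2)}u.
  \end{equation}
  Normalize the left side to be $1$. Then $|\nabla u|\lesssim1$ on
  $B(0,1)$, and it remains to bound $|\nabla u(0)|$ from below. If
  there were no such bound, a sequence of these functions would
  converge in $C^1_{\mathrm{loc}}(B(0,2))$ to a function that is
  $p$-harmonic for a limit metric and has a critical point at $0$. By
  \eqref{eq:doubling}, the limit is not constant. Its critical point
  is thus isolated and has nonzero index, so the functions in the
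  sequence eventually have critical points. This is a contradiction.
\end{proof}

Let $M\subset X$ be a closed annulus that is a union of tiles of one
level, with the metric given by their charts. Let $\ell\ge1$, and let
$\theta\colon M\to\R/\ell\Z$ be a Lipschitz map that takes each
boundary component homeomorphically onto $\R/\ell\Z$. Cut the cylinder
$(\R/\ell\Z)\times\R$, with coordinates $(\theta,y)$, along $\{y=0\}$,
and glue $M$ between the two halves by means of $\theta$. Call the
resulting surface $Y$. On each half, let $h(\theta)$ be the length of
the image of the edge of $\partial M$ that is glued at $\theta$. We
give $Y$ the metric $g_Y$ that agrees with the given one on $M$ and
equals
\begin{equation*}
  \frac{d\theta^2+dy^2}{(|y|+h(\theta))^2}
\end{equation*}
on the two halves. We put $y=0$ on $M$.

\begin{proposition}\label{prop:tube}
  For each $L_0\ge1$ there are $K,R\ge1$ and $r>0$, depending only on
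  $L_0$ and the data, such that for each $\ell\ge1$ there is
  $\delta>0$ with the following property. Suppose that the speed of
  $\theta$ along $\partial M$ is at most $\delta$, that it varies by a
  factor of at most $L_0$ on any two adjacent edges, and that
  \begin{equation*}
    \int_M|\nabla\theta|^p\,dA\le\delta.
  \end{equation*}
  Then there is a $K$-quasiconformal homeomorphism $E$ of $Y$ onto a
  smooth surface in $(\R/\ell\Z)\times\R^2$ such that:
  \begin{enumerate}
  \item $E(\theta,y)=(\theta,y,0)$ for $y\ge1$, and
    $E(\theta,y)=(\theta+c,y,0)$ for $y\le-1$, where $c$ is a
    constant.
  \item The set $\{|y|\le1\}$ is mapped into
    $(\R/\ell\Z)\times B(0,R)$.
  \item For every $x\in Y$, the image of the $g_Y$-ball $B(x,r)$ lies
    in a flat ball centered at $E(x)$.
  \end{enumerate}
  The number $\delta$ depends only on $\ell$, $L_0$, and the data.
\end{proposition}

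\begin{proof}
  In this proof, implied constants may also depend on $L_0$.

  We first smooth the metric. Round off the vertices of $M$, mollify
  $\theta$ along $\partial M$ at unit scale, and extend this
  reparametrization of the boundary over a collar. After this
  bi-Lipschitz change, a partition of unity gives a smooth metric $g$
  on $Y_2=\{|y|\le2\}$ that is bi-Lipschitz to $g_Y$. It has bounded
  geometry, meaning that in charts of a definite size it belongs to a
  fixed $C^\infty$-compact family. We can arrange that
  \begin{equation*}
    g=a(y)^{-2}(d\theta^2+dy^2)\quad\text{for }|y|\ge C\delta.
  \end{equation*}
  Here $a$ is a fixed even function, smooth and positive away from
  $0$, with $a(y)=|y|$ for $|y|\le3/2$, and constant near $\pm2$.

  Let $u\colon Y_2\to\R/\ell\Z$ minimize $\int|\nabla u|^p\,dA$ in the
  homotopy class of $\theta$, with free boundary values. Reflection
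  extends $u$ to a $p$-harmonic map on the double of $Y_2$, which is a
  torus. By Proposition~\ref{prop:pharm} and the Poincar\'e--Hopf
  theorem, $u$ has no critical points. In particular, it is smooth.
  Its conjugate $v$ is constant along each boundary circle, and is
  therefore single-valued. We choose its sign and additive constant so
  that $v=\pm V$ on $\{y=\pm2\}$, with $V>0$. Then
  \begin{equation*}
    (u,v)\colon Y_2\to(\R/\ell\Z)\times[-V,V]
  \end{equation*}
  is a covering that induces an isomorphism of fundamental groups.
  Hence it is a diffeomorphism. Put
  \begin{equation*}
    \rho=|\nabla u|_g,\qquad w=v+i\rho^q.
  \end{equation*}
  Lemma~\ref{lem:harnack} shows that $\rho$ is constant up to a
  bounded factor on a ball of definite radius about each point of
  $\{|y|\le1\}$.

  \emph{Behavior as $\delta\to0$.} All errors below are estimated in
  terms of $\delta$ and $\ell$, independently of $M$. Using $\theta$
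  as a competitor, we find that
  \begin{equation*}
    2V\ell=\int_{Y_2}\rho^p\,dA\le\ell\int_{-2}^2a^{p-2}\,dy+o(1).
  \end{equation*}
  On $\{|y|\ge C\delta\}$, the energy density is
  $|\xi|^pa^{p-2}\,d\theta\,dy$, where $\xi=(u_\theta,u_y)$. We have
  \begin{equation*}
    |\xi|^p\ge1+p(u_\theta-1)+c_p|\xi-(1,0)|^p,
  \end{equation*}
  and $u_\theta-1$ has integral zero over each horizontal circle. It
  follows that $V\to\int_0^2a^{p-2}\,dy$, and that $\xi\to(1,0)$ in
  $L^p(\{|y|\ge t\})$ for each $t>0$. By Proposition~\ref{prop:pharm}
  and the Schauder estimates, the latter convergence holds in
  $C^\infty$. Thus, after a constant is added to $u$, there is a
  constant $c$ such that on $\{t\le|y|\le1\}$ the function $u$ is
  $C^\infty$-close to $\theta$ for $y>0$, and to $\theta+c$ for $y<0$.
  On the same set, $w$ is $C^\infty$-close to
  \begin{equation*}
    w_0(y)=\frac{\sgn y}{q}\,|y|^q+i|y|^q.
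  \end{equation*}
  On $\{|y|\le2t\}$, which includes $M$, the maximum principle gives
  $|v|\lesssim t^q$ once $\delta$ is small. Since $v$ varies by
  $\gtrsim\rho^q$ on a ball of definite radius, we conclude that
  \begin{equation}\label{eq:wsmall}
    |w|\lesssim t^q\quad\text{on }\{|y|\le t\}.
  \end{equation}

  \emph{The embedding.} Let $\Phi$ be given by
  Lemma~\ref{lem:snowflake}. The arc $\Phi\circ w_0|_{[-1,1]}$ is
  smooth except at $0$. Extend its ends to disjoint smooth proper
  rays, and straighten these by a diffeomorphism $\Psi$ of $\R^2$. We
  can do this so that $\Psi\circ\Phi\circ w_0(y)=(y,0)$ for
  $1/4\le|y|\le1$, while the rest of the arc avoids
  $\{(y,0):|y|\ge1/4\}$. The map $\Psi$ depends only on $q$. On
  $\{|y|\le1\}$, define
  \begin{equation*}
    E_0=(u,\Psi\circ\Phi\circ w).
  \end{equation*}
  This map is injective because $(u,v)$ is, and $w$ is bounded by
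  \eqref{eq:wsmall} and the convergence to $w_0$.

  Fix a point $x$, and put $\rho_0=\rho(x)$. The differentials of
  $u/\rho_0$ and $v/\rho_0^q$ are orthonormal at $x$. By
  Lemma~\ref{lem:harnack} and the Schauder estimates, these functions
  are coordinates with bounded $C^2$ distortion on a ball of definite
  radius about $x$, and $\rho^q/\rho_0^q$ is bounded in $C^2$ there.
  Consider a box about $(u(x),w(x))$ in the $(u,w)$-space whose sides
  are small definite multiples of $\rho_0$, $\rho_0^q$, and
  $\rho_0^q$. The whole image of $(u,w)$ is a graph over the
  $(u,v)$-cylinder. It therefore meets the box in a single sheet,
  which has bounded $C^2$ norm once the box is rescaled to a cube.

  By Lemma~\ref{lem:snowflake}, the injective map
  $\mathrm{id}\times(\Psi\circ\Phi)$ takes this cube, with bounded
  $C^2$ distortion up to the scale factor $\rho_0$, onto a set
  containing a ball of radius $\approx\rho_0$ about $E_0(x)$. Hence
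  $E_0$ is a local quasisimilarity with bounded constant, and $E_0(x)$
  is the center of a flat ball of radius $\approx\rho_0$.

  Finally, let $E=E_0$ on $\{|y|\le1/2\}$, define $E$ by (1) on
  $\{|y|\ge1\}$, and interpolate in between with a fixed cut-off
  function of $y$. Fix $t$ so small that, by \eqref{eq:wsmall}, the
  image of $\{|y|\le t\}$ stays at a definite distance from
  $\{(\theta,y,0):|y|\ge1/4\}$. On $\{|y|\ge t\}$, the map $E$ is
  $C^2$-close to a fixed embedding, up to the rotation by $c$. For
  small $\delta$, it follows that $E$ is an embedding with the
  required properties.
\end{proof}

\section{Embedding in three-space}
Let $\cP$ be a mesh. We call an embedding $f\colon X\to\R^3$
\emph{$(K,r)$-good for $\cP$} if
\begin{itemize}
\item $f$ is a $K$-quasiconformal map of $(X,g_\cP)$ onto a smooth
  surface, and
\item for every $x\in X$, the image of the $g_\cP$-ball $B(x,r)$ lies
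  in a flat ball centered at $f(x)$.
\end{itemize}
By Proposition~\ref{prop:koebe}, such a map is quasisymmetric on balls
of a definite radius. Moreover, the image of such a ball contains all
points of $f(X)$ whose distance from the image of the center is less
than a definite multiple of its diameter. Chaining these balls, we
obtain a constant $A$, depending only on $K$, $r$, and the data, such
that for $\tau,\tau'\in\cP$
\begin{equation}\label{eq:tiles}
  \begin{aligned}
    \diam f(\tau)&\le A\diam f(\tau')&&\text{if }\tau\cap\tau'\ne\emptyset,\\
    \diam f(\tau)&\le A\dist(f(\tau),f(\tau'))&&\text{if }\tau\cap\tau'=\emptyset.
  \end{aligned}
\end{equation}
In addition, each point of $f(\tau)$ is the center of a flat ball of
radius $\diam f(\tau)/A$.

The essential feature of the next statement is that $K_*$ and $r_*$ do
not depend on $K$ and $r$.

\begin{proposition}\label{prop:step}
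  There are uniform constants $K_*$ and $r_*$ with the following
  property. Let $f$ be $(K,r)$-good for a mesh $\cP$, and let
  $\eps>0$. Then there is a mesh $\cP'$ refining $\cP$, and an
  embedding $f'$ that is $(K_*,r_*)$-good for $\cP'$, such that
  \begin{equation}\label{eq:close}
    \sup_{\tau'}|f'-f|\le\eps\diam f(\tau),\qquad
    \diam f'(\tau')\le\eps\diam f(\tau)
  \end{equation}
  whenever $\tau'\in\cP'$ is contained in $\tau\in\cP$. The depth of
  $\tau'$ in $\tau$ is at least $1$, and is bounded above in terms of
  $K$, $r$, $\eps$, and the data.
\end{proposition}

\begin{proof}
  Call a quantity \emph{controlled} if it is bounded in terms of $K$,
  $r$, $\eps$, and the data, where lengths near $f(\tau)$ are measured
  in units of $\diam f(\tau)$. For a piecewise smooth embedding, this
  refers to the number of pieces, to the derivatives of each order,
  and to the Lipschitz constant of the inverse. We must take care that
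  only uniform constants enter $K_*$ and $r_*$. The proof is divided
  into four claims.

  \begin{claim}\label{claim:faces}
    Let $\eps'>0$. There is a smooth surface $\Sigma$, an integer
    $m\ge1$, and an embedding $f_0$ in $\Sigma$ of the graph $\Gamma$
    formed by the boundaries of the tiles of $\cP^{(m)}$. All three
    are controlled in terms of $\eps'$ as well, and they have the
    following properties.
    \begin{enumerate}
    \item The map $f_0$ is smooth on each edge. At each vertex, the
      edges leave at equal angles and with uniformly comparable
      speeds.
    \item For $\sigma\in\cP^{(m)}$, the curves $f_0(\partial\sigma)$
      bound closed disks $F_\sigma$ that tile $\Sigma$. If
      $\sigma\subset\tau\in\cP$, then
      $\diam(F_\sigma\cup f(\sigma))\le\eps'\diam f(\tau)$, and the
      points of $F_\sigma$ are centers of flat balls of radius
      $\gtrsim\diam f(\tau)/A$.
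    \end{enumerate}
  \end{claim}
  \begin{proof}[Proof of Claim~\ref{claim:faces}]
    Mollify the signed distance to $f(X)$ at a scale that is a small
    multiple of the local size of the tiles. The zero set is a
    controlled smooth surface $\Sigma$, which is $C^1$-close to $f(X)$
    and has flat balls of comparable size. We compose $f$ with the
    projection to $\Sigma$. Near each tile, this map and its inverse
    have controlled moduli of continuity. Tiles of $\cP^{(m)}$ have
    $g_\cP$-diameter $\lesssim\kappa^m$, so their images are as small
    as required for a controlled $m$.

    Choose a round disk of small controlled radius about the image of
    each vertex of $\Gamma$. Keep the part of each edge between its
    last exit from one disk and its next entry into the other. By the
    moduli of continuity, the distances of these arcs from one another
    and from the remaining disks have controlled lower bounds. Replace
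    each arc by a nearby arc in a fine square grid, with its corners
    rounded. Connect the ends to the centers within the disks, keeping
    the cyclic order and arriving at equal angles. The new graph
    differs from $f(\Gamma)$ by a small isotopy. Finally, parametrize
    its edges smoothly, with matching speeds at the vertices.
  \end{proof}

  We fix $\eps'$ much smaller than $\eps$ and $1/A^2$. The union of
  each face $F_\sigma$ with its neighbors then lies well inside a flat
  ball. Since $\Gamma$ has degree at most $3$, all angles of the faces
  are $2\pi/3$ or $\pi$. From now on, the faces are treated
  independently.

  \begin{claim}\label{claim:collar}
    There is a controlled $k>m$ such that each $\sigma\in\cP^{(m)}$
    contains in its interior a Jordan curve $J$ made of edges of
    $\cP^{(k)}$, and a tile $D\in\cP^{(k)}$ strictly inside $J$, with
    the following property. The map $f_0$ extends to a homeomorphism
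    $G$ of the annulus between $\partial\sigma$ and $J$ onto the
    annulus between $\partial F_\sigma$ and a controlled smooth Jordan
    curve $Z$ in $F_\sigma$. For the metric of $\cP^{(k)}$, the map
    $G$ is a local quasisimilarity with uniform constant and
    controlled scale factors.
  \end{claim}
  \begin{proof}[Proof of Claim~\ref{claim:collar}]
    We work in a planar projection of $F_\sigma$. Choose a continuous,
    piecewise smooth inward unit vector field $\nu$ along the
    boundary, making angles of at least $\pi/4$ with it. Then
    $(x,s)\mapsto f_0(x)+s\nu(x)$ parametrizes a controlled collar.

    Let $j$ be large. In the metric of $\cP^{(j)}$, the curve
    $\partial\sigma$ has a thin piecewise linear collar
    $U\cong\partial\sigma\times[0,1]$ in $\sigma$. This product
    structure is uniformly bi-Lipschitz, since it can be assembled
    from finitely many local models. By
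    Proposition~\ref{prop:model}(4) and Claim~\ref{claim:faces},
    adjacent edges of $\cP^{(j)}$ in $\partial\sigma$ have images of
    uniformly comparable length, once $j$ is large. Let $b$ be a
    continuous function on $\partial\sigma$, linear on these edges and
    uniformly comparable to the lengths of their images. Put
    \begin{equation*}
      G(x,t)=f_0(x)+t\,b(x)\nu(x),\qquad(x,t)\in U.
    \end{equation*}
    As $j\to\infty$, the variation of $\nu$ and of $f_0'$ along each
    edge becomes negligible. Hence, for a controlled $j$, the map $G$
    is a piecewise smooth embedding and a local quasisimilarity with
    uniform constant.

    Let $k=j+k_0$, where $k_0$ is uniform and so large that the tiles
    of $\cP^{(k)}$ are small compared with the width of $U$. Then the
    interior of $U$ contains an edge cycle $J$ that separates its
    boundary components, and $\sigma\setminus U$ contains a tile $D$.
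    The metrics of $\cP^{(j)}$ and $\cP^{(k)}$ are uniformly
    bi-Lipschitz. The curve $G(J)$ is piecewise smooth and controlled,
    and its angles are uniformly bounded away from $0$ and $2\pi$. We
    round off its corners by composing $G$ with a uniformly
    bi-Lipschitz homeomorphism supported in small disjoint disks of
    controlled radius.
  \end{proof}

  Let $M=M_\sigma$ be the closed annulus between $J$ and $\partial D$.
  Let $\phi$ be a conformal map of the unit disk onto the part of
  $F_\sigma$ inside $Z$, taking $0$ to a point farthest from $Z$. By
  boundary regularity, $\phi$ extends to a controlled diffeomorphism
  on a slightly larger disk. Define $G$ on $D$ to be a uniformly
  bi-Lipschitz map onto the unit disk, with the same orientation
  behavior as $G$ has on the collar, followed by $\phi$. The images of
  the collar and of $D$ now fill $F_\sigma$.

  For large $\ell$, introduce coordinates $(\theta,y)$ near $Z$ by
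  \begin{equation*}
    (\theta,y)\mapsto\phi\bigl(e^{2\pi(y+i\theta)/\ell}\bigr).
  \end{equation*}
  Let $T(\theta,y,z)$ be obtained by moving from this point in the
  direction normal to $\Sigma$, by $z$ times the conformal factor of
  these coordinates at $(\theta,0)$. As $\ell\to\infty$, the map $T$
  becomes $C^2$-close to a similarity on each ball of fixed radius
  centered on $(\R/\ell\Z)\times\{0\}$, at a controlled rate.

  \begin{claim}\label{claim:hyp}
    There is a uniform $L_0$ with the following property. Given
    $\ell$, for all sufficiently large $n$, the map $\theta\circ G$ on
    $\partial M$ has an extension to $M$ that satisfies the hypotheses
    of Proposition~\ref{prop:tube} for the metric of $\cP^{(k+n)}$. If
    $\ell$ is controlled, so is the threshold for $n$.
  \end{claim}
  \begin{proof}[Proof of Claim~\ref{claim:hyp}]
    In the metric of $\cP^{(k)}$, the annulus $M$ has a controlled
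    number of tiles. The two boundary maps are controlled bi-Lipschitz
    homeomorphisms of the same degree. They therefore extend to a map
    $\theta\colon M\to\R/\ell\Z$ whose Lipschitz constant is a
    controlled multiple of $\ell$. In the metric of $\cP^{(k+n)}$,
    Proposition~\ref{prop:model}(3) gives
    \begin{equation*}
      |\nabla\theta|\le C\ell\kappa^n,\qquad
      \int_M|\nabla\theta|^p\,dA\le C\ell^p(N\kappa^p)^n,
    \end{equation*}
    with $C$ controlled. Both bounds tend to zero by
    \eqref{eq:subcritical}. On small enough balls, $\theta\circ G$
    distorts the boundary by a uniformly bounded factor after
    rescaling. By Proposition~\ref{prop:model}(3) and (4), its speed
    therefore varies by a uniformly bounded factor on adjacent edges
    of $\cP^{(k+n)}$.
  \end{proof}

  Let $R$ be the uniform constant that Proposition~\ref{prop:tube}
  provides for this $L_0$. Fix a controlled $\ell$ so large that the
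  solid tori $T((\R/\ell\Z)\times B(0,100R))$ are embedded, pairwise
  disjoint, and much thinner than their faces. We also require that
  they meet $\Sigma$ only in $\{z=0\}$, and that $T$ be nearly a
  similarity on balls of radius $100R$. Then fix $n$ as in
  Claim~\ref{claim:hyp}, and let $E$ and $c$ be given by
  Proposition~\ref{prop:tube}.

  Define $\cP'$ as follows. Inside the annuli $M_\sigma$, use the
  tiles of $\cP^{(k+n)}$. Replace every other tile $\tau$ of
  $\cP^{(k)}$ by $\cW_n(\tau)$. This is a mesh of controlled depth.
  Let $W$ be the homeomorphism given on each of the latter tiles by
  Lemma~\ref{lem:whitney}.

  We now define $f'$. On $M_\sigma$, put $f'=T\circ E$. Outside the
  annuli, consider the point $G(W(x))$. If it has coordinates
  $(\theta,y)$ with $|y|\le1$, put $f'(x)=T(E(\theta,y))$. Otherwise
  put $f'(x)=G(W(x))$, except that on $D$ we precompose $\phi$ with
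  the r otation by the angle $2\pi c/\ell$. By
  Proposition~\ref{prop:tube}(1), these definitions fit together. They
  agree across $\Gamma$, because $W$ is the identity there and
  $G=f_0$. The result is a homeomorphism onto a smooth surface that
  coincides with $\Sigma$ outside the solid tori. Since $f'(\sigma)$
  lies in the union of $F_\sigma$ and its solid torus,
  \eqref{eq:close} follows from Claim~\ref{claim:faces}.

  \begin{claim}\label{claim:good}
    The map $f'$ is $(K_*,r_*)$-good for $\cP'$, with uniform $K_*$
    and $r_*$.
  \end{claim}
  \begin{proof}[Proof of Claim~\ref{claim:good}]
    Each of $W$, $G$, $E$, and $T$ has uniformly bounded dilatation,
    and piecewise linear curves are removable. This gives $K_*$.

    To find $r_*$, first note that Proposition~\ref{prop:tube}(3)
    remains true for $T\circ E$ on $\{|y|\le20R\}$, with a smaller
    uniform radius. For points mapped to this region, it thus suffices
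    to show that the $g_{\cP'}$-ball $B(x,t)$ corresponds to a set
    whose $g_Y$-diameter tends to zero with $t$, at a uniform rate. On
    $M$, the two metrics agree.

    Suppose that $x\in\partial M$. If we refine the tiles on both
    sides of $\partial M$ by $\cW_n$, then Lemma~\ref{lem:whitney}
    extends $W$ across $\partial M$. By Proposition~\ref{prop:koebe},
    $W$ is therefore uniformly quasisymmetric on a ball of uniform
    radius about $x$. It is the identity on $\partial M$, and $G$ is a
    quasisimilarity with uniform constant at these scales, provided
    that $n$ exceeds a controlled threshold. Hence the part of
    $B(x,t)$ outside $M$ has $(\theta,y)$-diameter at most
    $\eta(t)h(\theta(x))$, for a uniform $\eta$ with $\eta(0+)=0$.
    This is the required estimate. It also takes care of all points
    within a small uniform distance $r_1$ of $\partial M$.

    Suppose now that $x$ is at distance at least $r_1$ from all the
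    annuli. Then $G\circ W$, with the rotation included on $D$, maps
    $B(x,r_1)$ quasiconformally into a flat part of $\Sigma$, and the
    image avoids all the curves $Z$. Let $z$ be the image of $x$, and
    let $\Delta$ be its distance to these curves. By
    Proposition~\ref{prop:koebe}, the image of $B(x,t)$ has diameter
    at most $\eta(t)\Delta$. If $z$ has a coordinate $|y|\le10R$, this
    is again the required estimate. Otherwise $B(z,\Delta/2)$ misses
    the region where $\Sigma$ was changed. It is then a flat ball, and
    it contains $f'(B(x,t))$ for a uniform $t$.
  \end{proof}

  This completes the proof of Proposition~\ref{prop:step}.
\end{proof}

\subsection{Passing to the limit}
The last step is a standard comparison of two metrics by means of a
common sequence of tilings; see \cite{BHM} for a general treatment.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $\cP_0=\cC_0$. By \eqref{eq:count}, it has one of finitely many
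  combinatorial types. Since $X$ is orientable, there is a uniformly
  bi-Lipschitz map $f_0$ of $(X,g_{\cP_0})$ onto one of finitely many
  smooth surfaces in $\R^3$. After enlarging $K_*$ and decreasing
  $r_*$, we may assume that $f_0$ is $(K_*,r_*)$-good. Let $A\ge1$ be
  the corresponding constant in \eqref{eq:tiles}, and put
  $\eps=1/(100A)$.

  Repeated use of Proposition~\ref{prop:step} gives meshes $\cP_k$ and
  embeddings $f_k$, each $(K_*,r_*)$-good for $\cP_k$. The depth of
  $\cP_{k+1}$ in $\cP_k$ is uniformly bounded. By \eqref{eq:close},
  the maps $f_k$ converge uniformly to a map $f$, and
  \begin{equation*}
    \sup_\tau|f-f_k|\le2\eps\diam f_k(\tau)\quad\text{for }\tau\in\cP_k.
  \end{equation*}
  Hence $\diam f(\tau)\approx\diam f_k(\tau)$, and $f$ satisfies
  \eqref{eq:tiles} for every $\cP_k$, with $2A$ in place of $A$. In
  particular, $f$ is injective.

  Let $d'$ denote either $d$ or the metric $|f(x)-f(y)|$. In both
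  cases, intersecting tiles of $\cP_k$ have comparable diameters, and
  the distance between disjoint tiles is $\gtrsim$ their diameters.
  Fix $x\in X$, choose nested tiles $\tau_k\in\cP_k$ containing $x$,
  and put $s_k=\diam_{d'}\tau_k$. Each $\tau_k$ is a connected union
  of boundedly many tiles of $\cP_{k+1}$, so $s_{k+1}\approx s_k$.
  Together with Proposition~\ref{prop:model}(1) and \eqref{eq:close},
  this gives uniform constants $0<\alpha\le\beta<1$ such that
  \begin{equation}\label{eq:geometric}
    \alpha^{k-l}\lesssim s_k/s_l\lesssim\beta^{k-l}\quad\text{for }k\ge l.
  \end{equation}

  For $y\ne x$, let $k(y)$ be the first index $k$ such that $y$ lies
  in a tile of $\cP_k$ disjoint from $\tau_k$. This index does not
  depend on the choice of $d'$, and $d'(x,y)\approx s_{k(y)}$. By
  \eqref{eq:geometric}, in either metric the ratio $d'(x,y)/d'(x,z)$
  lies between two exponential functions of $k(z)-k(y)$. It follows
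  that $f$ is quasisymmetric with distortion function
  $C\max\{t^\gamma,t^{1/\gamma}\}$, for uniform $C$ and $\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
  Sufficiency follows from Theorem~\ref{thm:main}, since linear local
  contractibility is a quasisymmetric invariant.

  Conversely, we may assume that $X\subset\R^3$, so that $X$ is
  orientable. Suppose that every point of a small cube of side $r$
  lies within $\eps r$ of $X$. Triangulate the cube with mesh
  $\eps r$, send each vertex to a nearest point of $X$, and extend
  over the skeleta using linear local contractibility. This gives a
  continuous map of the cube into $X$ that moves points by at most
  $C(\Lambda)\eps r$. If $\eps$ is small in terms of $\Lambda$, then
  by Brouwer's theorem its image has an interior point, which is
  impossible. Thus $X$ is porous, and its Assouad dimension is less
  than $3$ \cite{Luukkainen}. A compact connected space is
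  quasisymmetrically equivalent to an Ahlfors $Q$-regular space for
  every $Q$ greater than its Assouad dimension
  \cite[Chapter~14]{Heinonen}. Hence the conformal dimension of $X$ is
  less than $3$.
\end{proof}

\begin{thebibliography}{BHM26}

\bibitem[Ahl06]{Ahlfors}
L.~V. Ahlfors, \emph{Lectures on quasiconformal mappings}, second ed.,
University Lecture Series, vol.~38, Amer. Math. Soc., 2006.

\bibitem[AS01]{AlessandriniSigalotti}
G.~Alessandrini and M.~Sigalotti, \emph{Geometric properties of solutions
to the anisotropic $p$-Laplace equation in dimension two}, Ann. Acad. Sci.
Fenn. Math. \textbf{26} (2001), 249--266.

\bibitem[Ass83]{Assouad}
P.~Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math.
France \textbf{111} (1983), 429--448.

\bibitem[BS26]{BianShen}
Y.~K. Bian and Y.~T. Shen, \emph{Conformal dimension and one-step energies
of inverse branches for expanding Thurston maps}, arXiv:2612.43275.

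\bibitem[Bis99]{Bishop}
C.~J. Bishop, \emph{A quasisymmetric surface with no rectifiable curves},
Proc. Amer. Math. Soc. \textbf{127} (1999), 2035--2040.

\bibitem[BHM26]{BHM}
M.~Bonk, M.~Hlushchanka, and D.~Meyer, \emph{Quasi-visual approximations},
arXiv:2601.14462.

\bibitem[BK02]{BonkKleiner}
M.~Bonk and B.~Kleiner, \emph{Quasisymmetric parametrizations of
two-dimensional metric spheres}, Invent. Math. \textbf{150} (2002), 127--183.

\bibitem[BM17]{BonkMeyer}
M.~Bonk and D.~Meyer, \emph{Expanding Thurston maps}, Mathematical Surveys
and Monographs, vol.~225, Amer. Math. Soc., 2017.

\bibitem[DT99]{DavidToro}
G.~David and T.~Toro, \emph{Reifenberg flat metric spaces, snowballs, and
embeddings}, Math. Ann. \textbf{315} (1999), 641--710.

\bibitem[DE86]{DouadyEarle}
A.~Douady and C.~J. Earle, \emph{Conformally natural extension of
homeomorphisms of the circle}, Acta Math. \textbf{157} (1986), 23--48.

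\bibitem[Flo03]{Floater}
M.~S. Floater, \emph{One-to-one piecewise linear mappings over
triangulations}, Math. Comp. \textbf{72} (2003), 685--696.

\bibitem[Gar61]{Garsia}
A.~M. Garsia, \emph{An imbedding of closed Riemann surfaces in Euclidean
space}, Comment. Math. Helv. \textbf{35} (1961), 93--110.

\bibitem[GW18]{GeyerWildrick}
L.~Geyer and K.~Wildrick, \emph{Quantitative quasisymmetric uniformization
of compact surfaces}, Proc. Amer. Math. Soc. \textbf{146} (2018), 281--293.

\bibitem[Ha{\"\i}15]{Haissinsky}
P.~Ha\"issinsky, \emph{Hyperbolic groups with planar boundaries}, Invent.
Math. \textbf{201} (2015), 239--307.

\bibitem[HP08]{HaissinskyPilgrim}
P.~Ha\"issinsky and K.~M. Pilgrim, \emph{Thurston obstructions and Ahlfors
regular conformal dimension}, J. Math. Pures Appl. \textbf{90} (2008),
229--241.

\bibitem[Hei01]{Heinonen}
J.~Heinonen, \emph{Lectures on analysis on metric spaces}, Universitext,
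Springer-Verlag, 2001.

\bibitem[Laa02]{Laakso}
T.~J. Laakso, \emph{Plane with $A_\infty$-weighted metric not bilipschitz
embeddable to $\R^n$}, Bull. London Math. Soc. \textbf{34} (2002), 667--676.

\bibitem[Luu98]{Luukkainen}
J.~Luukkainen, \emph{Assouad dimension: antifractal metrization, porous sets,
and homogeneous measures}, J. Korean Math. Soc. \textbf{35} (1998), 23--76.

\bibitem[Mac08]{Mackay}
J.~M. Mackay, \emph{Existence of quasi-arcs}, Proc. Amer. Math. Soc.
\textbf{136} (2008), 3975--3981.

\bibitem[MT10]{MackayTyson}
J.~M. Mackay and J.~T. Tyson, \emph{Conformal dimension: theory and
application}, University Lecture Series, vol.~54, Amer. Math. Soc., 2010.

\bibitem[Man88]{Manfredi}
J.~J. Manfredi, \emph{$p$-harmonic functions in the plane}, Proc. Amer. Math.
Soc. \textbf{103} (1988), 473--479.

\bibitem[Mey10]{Meyer}
D.~Meyer, \emph{Snowballs are quasiballs}, Trans. Amer. Math. Soc.
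\textbf{362} (2010), 1247--1300.

\bibitem[NR23]{NtalampekosRomney}
D.~Ntalampekos and M.~Romney, \emph{Polyhedral approximation of metric
surfaces and applications to uniformization}, Duke Math. J. \textbf{172}
(2023), 1673--1734.

\bibitem[Ope26]{OpenAI}
OpenAI, \emph{A modulus proof of Cannon's conjecture}, preprint, 2026,
\texttt{github.com/openai/math}.

\bibitem[Raj17]{Rajala}
K.~Rajala, \emph{Uniformization of two-dimensional metric surfaces}, Invent.
Math. \textbf{207} (2017), 1301--1375.

\bibitem[RV17]{RomneyVellis}
M.~Romney and V.~Vellis, \emph{Bi-Lipschitz embedding of the generalized
Grushin plane into Euclidean spaces}, Math. Res. Lett. \textbf{24} (2017),
1177--1203.

\bibitem[Tol84]{Tolksdorf}
P.~Tolksdorf, \emph{Regularity for a more general class of quasilinear
elliptic equations}, J. Differential Equations \textbf{51} (1984), 126--150.

\bibitem[V{\"a}i81]{Vaisala}
J.~V\"ais\"al\"a, \emph{Quasisymmetric embeddings in Euclidean spaces}, Trans.
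Amer. Math. Soc. \textbf{264} (1981), 191--204.

\end{thebibliography}
\end{document}
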